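\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{itheorem}{Theorem}
\renewcommand{\theitheorem}{\Alph{itheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathscr A}
\newcommand{\hA}{\widehat{\mathscr A}}
\newcommand{\Sh}{\mathscr S}
\newcommand{\cur}{\mathscr C_Q\mathfrak g}
\newcommand{\dcur}{\dot{\mathscr C}_Q\mathfrak g}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\hSym}{\widehat{\mathrm{Sym}}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Current algebras and the center conjecture]{Current algebras, Kac--Moody 2-categories and the center conjecture}
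\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the trace of the categorified quantum group for every symmetrizable Kac--Moody algebra, every choice of scalars and every field. It is a current algebra with an explicit presentation. The traces of cyclotomic KLR algebras have graded dimensions given by a fermionic formula, and in characteristic $0$ they are the Weyl modules. We also prove the center conjecture: in every symmetrizable type and over every commutative ring, the center of a cyclotomic KLR algebra consists of the symmetric polynomials in the dots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A linear category can be decategorified by taking its Grothendieck group or by taking its {\bf trace}, the span of all endomorphisms modulo the relation $fg=gf$. The trace remembers endomorphisms of positive degree, and so is usually much larger. For the categorified quantum group $\U^*=\U^*_Q(\g)$ of type ADE, Beliakova, Habiro, Lauda and Webster \cite{BHLW} showed that the trace is the current algebra of $\g$. They, and independently Shan, Varagnolo and Vasserot \cite{SVV}, also identified the traces of the cyclotomic KLR algebras $R^\lambda$ and of their deformations $\check R^\lambda$ with the local and global Weyl modules.

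These proofs rest on the known structure of Weyl modules in finite type. In infinite type, the algebra presented in \cite{BHLW} is no longer $\mathbf U(\g[t])$. That paper leaves open whether it still maps injectively to the trace, or whether further relations are needed. We answer this question for all symmetrizable $\g$, using a current algebra $\cur$ defined in Section~\ref{sec:current}. For simply-laced $\g$ and the scalars used in \cite{BHLW}, it is exactly the algebra defined there.

Let $Y^+$ be the positive cone of the root lattice and put $d_i=(\alpha_i,\alpha_i)/2$. For a dominant weight $\lambda$, set
\begin{equation}\label{eq:H}
\mathsf H_\lambda=\sum_{\gamma_1\ge\gamma_2\ge\cdots}
\frac{q^{2(\lambda,\gamma_1)-\sum_m(\gamma_m,\gamma_m)}}{\prod_{m\ge1}[\gamma_m-\gamma_{m+1}]}\;e^{\gamma_1+\gamma_2+\cdots},
\end{equation}
where the sum is over eventually zero sequences in $Y^+$, and $[\sum_in_i\alpha_i]=\prod_i\prod_{s=1}^{n_i}(1-q^{-2d_is})$.

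\begin{itheorem}\label{thm:A}
Let $\g$ be symmetrizable and let $Q$ be a homogeneous choice of scalars over a field $\kk$. Then
\[\sum_{\alpha\in Y^+}\dim_q\Tr(R^\lambda_\alpha)\,e^\alpha=\mathsf H_\lambda/\mathsf H_0 .\]
If $\kk$ has characteristic $0$, then $\Tr(R^\lambda)$ and $\Tr(\check R^\lambda)$ are the local and global Weyl modules of $\cur$.
\end{itheorem}

In arbitrary characteristic, we give a presentation of $\Tr(R^\lambda)$ over one half of the current algebra (Theorem~\ref{thm:iso}). For symmetric $\g$, the quotient $\mathsf H_\lambda/\mathsf H_0$ is, up to normalization, Hausel's formula for the Betti numbers of quiver varieties \cite{Hau}.

\begin{itheorem}\label{thm:B}
For every symmetrizable $\g$, every field and every homogeneous $Q$, the trace $\Tr(\U^*_Q(\g))$ is isomorphic to the idempotented current algebra $\dcur$.
\end{itheorem}

Thus no further relations are needed. For symmetric $\g$, the root multiplicities of $\cur$ turn out to be given by Kac polynomials (Corollary~\ref{cor:kac}).

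The center of $R^\lambda_\alpha$ is dual to its trace. The {\bf center conjecture} asserts that it consists of the symmetric polynomials in the dots; see \cite{SVV,HL,HMSW}. It follows in type ADE and characteristic $0$ from the work above and \cite{Webc}, and for the degenerate cyclotomic Hecke algebras from Brundan's work \cite{Bru}. Further cases are treated in \cite{HL}. Recently Hu, Mathas, Shi and Webster \cite{HMSW} identified the subalgebra of symmetric polynomials with the cohomology of a quiver variety, for any graph without loops and any field. They deduced the conjecture in type $A^{(1)}_{e-1}$ in characteristic $p$, provided $p=0$, $p\nmid e$ or $p=e$. Their criterion for the remaining cases is an upper bound on the dimension of the center. We prove the conjecture in general.

\begin{itheorem}\label{thm:C}
Let $\g$ be symmetrizable and let $\kk$ be any commutative ring. For every choice of scalars, homogeneous or not, and all monic cyclotomic polynomials $\mathbf c$, the center of the cyclotomic KLR algebra $R^{\mathbf c}_\alpha$ is the image of the symmetric polynomials in the dots. The center and the trace are finitely generated projective $\kk$-modules, they commute with base change, and their common rank depends only on $\g$, $\alpha$ and the degrees of the cyclotomic polynomials.
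\end{itheorem}

In particular, over a field every nonzero $R^\lambda_\alpha$ is a single block, as conjectured in \cite{SVV}. Combined with \cite{HMSW}, the theorem identifies the full center with the cohomology of the quiver variety in every characteristic (Corollary~\ref{cor:center}).

The proofs are algebraic. The trace of the KLR algebras is a quotient of an explicitly presented algebra $\A$. After allowing negative powers of the dots, linear forms on this algebra are described by rational functions. These forms make up a commutative algebra $\Sh$, which is generated by iterated residues. The main step, Theorem~\ref{thm:ext}, says that $\Sh$ behaves as an injective $\A$-module. Hence every trace on $R^\lambda_\alpha$ extends to an element of $\Sh$. When we restrict back, a product of residues collapses to a single residue, so all traces are multiples of one of them by symmetric polynomials.

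Several ideas come from earlier work. The filtration of $\Sh$ by multipartitions is that of Feigin and Stoyanovsky \cite{FS}, and the use of products of level one forms follows Georgiev \cite{Geo}. Jindal and Negu\c t \cite{JN} proved a generation theorem analogous to Proposition~\ref{prop:gen} for shuffle algebras of quivers with $\hbar\neq0$. Muthiah and Weekes \cite{MW} obtained Hua's formula from Coulomb branches in the same setting. The use of the degree of the symmetrizing form in Theorem~\ref{thm:iso} comes from \cite{BHLW,SVV}.

Sections~\ref{sec:trace} and \ref{sec:current} contain the definitions. In Section~\ref{sec:hom} we map $\A$ onto the trace of the KLR algebras. Section~\ref{sec:corr} describes $\Sh$, and Section~\ref{sec:inj} proves injectivity. Theorem~\ref{thm:C} is proved in Section~\ref{sec:center}, and Theorems~\ref{thm:A} and \ref{thm:B} are completed in Section~\ref{sec:decat}.

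\section{Traces and KLR algebras}\label{sec:trace}

\subsection{Traces}
For an algebra $C$, the trace $\Tr(C)=C/[C,C]$ is also the trace of the category of finitely generated projective $C$-modules. It is a module over the center of $C$. We write $[f]$ for the class of an endomorphism $f$.

\begin{lem}\label{lem:euler}
Let $P_\bullet$ be a finite resolution of a module $N$ by finitely generated projectives. If a central element $g$ kills $N$, then $g\sum_s(-1)^s[1_{P_s}]=0$.
\end{lem}
\begin{proof}
On $P_\bullet$ we have $g=dh+hd$ for a homotopy $h$, and the terms cancel in pairs in the trace.
\end{proof}

\begin{lem}\label{lem:split}
Let $e\in C$ be an idempotent such that $Ce\otimes_{eCe}eC\to CeC$ is bijective, and suppose $C=H\oplus CeC$ for a subalgebra $H$, not necessarily unital. Then $\Tr(H)\oplus\Tr(eCe)\to\Tr(C)$ is bijective.
\end{lem}
\begin{proof}
We have $[C,C]=[H,H]\oplus[C,CeC]$. The map $a\otimes b\mapsto[ba]$ identifies $CeC/[C,CeC]$ with $\Tr(eCe)$.
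\end{proof}

\subsection{KLR algebras}
Fix a symmetrizable generalized Cartan matrix $(a_{ij})_{i,j\in I}$ with $I$ finite and $(\alpha_i,\alpha_j)=d_ia_{ij}$. We call the elements of $I$ colors. A {\bf choice of scalars} over a commutative ring $\kk$ consists of polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ for $i\ne j$. Each is a combination of monomials $u^rv^s$ with $d_ir+d_js\le-(\alpha_i,\alpha_j)$, and the coefficient $t_{ij}$ of $u^{-a_{ij}}$ is a unit. We call $Q$ {\bf homogeneous} if only monomials with equality occur. Every homogeneous $Q$ is a specialization of the universal one over the domain $\mathbb O$, obtained from $\mathbb Z$ by adjoining its coefficients and the $t_{ij}^{-1}$.

{\bf Unless we say otherwise, $\kk$ is a field and $Q$ is homogeneous.}

For $\alpha=\sum n_i\alpha_i\in Y^+$ of height $n$, let $R_\alpha$ be the KLR algebra \cite{KL1,KL2,Rou}, with idempotents $e(\mathbf i)$, dots $y_a$ and crossings $\psi_a$. A dot of color $i$ has degree $2d_i$, and $\psi_a^2e(\mathbf i)=Q_{i_ai_{a+1}}(y_a,y_{a+1})e(\mathbf i)$ when $i_a\ne i_{a+1}$. Let $\Sym_\alpha$ be the ring of polynomials in $n_i$ variables of each color $i$ that are symmetric in each color. It is central in $R_\alpha$. Let $\hSym_\alpha$ be the corresponding ring of Laurent polynomials. Concatenation of diagrams gives the induction product $\circ$ of modules and makes $\Tr(R)=\bigoplus_\alpha\Tr(R_\alpha)$ an algebra.

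Let $\lambda$ be dominant and $m_i=\langle i,\lambda\rangle$. Given monic polynomials $c_i$ of degree $m_i$, the {\bf cyclotomic quotient} $R^{\mathbf c}_\alpha$ is defined by the relations $c_{i_n}(y_n)e(\mathbf i)=0$. Reflecting diagrams turns this into the usual condition on the first strand. We write $R^\lambda_\alpha$ when $c_i=u^{m_i}$. We write $\check R^\lambda_\alpha$ when the lower coefficients of the $c_i$ are the generators of a polynomial ring $\mathbb A_\lambda$. Put $d_{\lambda,\alpha}=2(\lambda,\alpha)-(\alpha,\alpha)$.

\begin{thm}\label{thm:known}
Let $\kk$ be a nonnegatively graded noetherian ring, and suppose that $Q_{ij}$ and $c_i$ are homogeneous for the total grading.
\begin{enumerate}
\item $R^{\mathbf c}_\alpha$ is a finitely generated projective $\kk$-module \cite[Cor.~4.4, Thm.~4.5]{KK}.
\item If the degree $0$ part of $\kk$ is a field, $R^{\mathbf c}_\alpha$ has a symmetrizing form of degree $-d_{\lambda,\alpha}$ \cite[Prop.~3.10]{SVV}.
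\item Over a field, $R^\lambda_\alpha\ne0$ if and only if $\lambda-\alpha$ is a weight of the integrable module $V(\lambda)$ \cite[Thm.~6.2]{KK}.
\end{enumerate}
\end{thm}

\subsection{Division ideals}
Let $P(z)$ be a polynomial over a commutative ring $L$. Let $J_k(P)\subset L[u_1,\dots,u_k]^{S_k}$ be the ideal generated by the coefficients of the remainder of $P(z)$ on division by $\prod_a(z-u_a)$. Write $\Delta=\prod_{a<b}(u_a-u_b)$.

\begin{lem}\label{lem:J}\hfill
\begin{enumerate}
\item In the expansion of $P(z)/\prod_a(z-u_a)$ in powers of $z^{-1}$, the coefficients of the negative powers lie in $J_k(P)$.
\item $\Delta\cdot J_k(P)\subset(P(u_1),\dots,P(u_k))$ in $L[u_1,\dots,u_k]$.
\item In the nilHecke algebra on $k$ strands over $L$, the element $P(u_k)$ and the set $J_k(P)$ generate the same two-sided ideal.
\item $J_{k+k'}(PP')$ lies in the ideal generated by $J_k(P)$ and $J_{k'}(P')$, the latter taken in the last $k'$ variables.
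\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (4) are immediate. The remainder takes the value $P(u_a)$ at $u_a$, so (2) is Cramer's rule. The nilHecke algebra is the endomorphism algebra of $L[u_1,\dots,u_k]$ as a free module over the symmetric polynomials. Since $1,u_k,\dots,u_k^{k-1}$ are part of a basis, the matrix entries of $P(u_k)$ generate $J_k(P)$. This gives (3).
\end{proof}

In $\Sym_{k\alpha_i+l\alpha_j}$, we write $u_a$ for the variables of color $i$ and $v_b$ for those of color $j$. We put
\[\widetilde Q(z)=\prod_{b=1}^lQ_{ij}(z,v_b),\qquad J^{ij}_{k,l}=J_k(\widetilde Q),\qquad J^\lambda_{i,k}=J_k(z^{m_i})\subset\Sym_{k\alpha_i}.\]

\section{The current algebra $\cur$}\label{sec:current}

\subsection{Definition}
First let $\kk$ have characteristic $0$. Define $b_{ij,r}\in\kk[v]$ by
\[\sum_{r\ge0}b_{ij,r}(v)z^{-r-1}=\begin{cases}2/(z-v)&i=j,\\-\partial_zQ_{ij}(z,v)/Q_{ij}(z,v)&i\ne j.\end{cases}\]
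The {\bf current algebra} $\cur$ has generators $x^\pm_{i,r}$ and $\xi_{i,r}$ of degree $2d_ir$, for $i\in I$ and $r\ge0$. Write $x^\pm_i(p)=\sum p_rx^\pm_{i,r}$ for a polynomial $p=\sum p_rv^r$. The relations are
\begin{gather}
[\xi_{i,r},\xi_{j,s}]=0,\qquad[x^\pm_{i,r},x^\pm_{i,s}]=0,\tag{R1}\\
[\xi_{i,r},x^\pm_j(p)]=\pm x^\pm_j(b_{ij,r}\,p),\tag{R2}\\
[x^+_{i,r},x^-_{j,s}]=\delta_{ij}\,\xi_{i,r+s},\tag{R3}\\
\sum_{\mathbf r,s}g_{\mathbf r,s}\,[x^\pm_{i,r_1},[\cdots[x^\pm_{i,r_k},x^\pm_{j,s}]\cdots]]=0.\tag{R4}
\end{gather}
In (R4) we take $i\ne j$, $1\le k\le1-a_{ij}$, and $\sum g_{\mathbf r,s}u_1^{r_1}\cdots u_k^{r_k}v^s\in J^{ij}_{k,1}$. For $k=1-a_{ij}$ this ideal contains $1$, so (R4) includes the Serre relations, and then it holds for all larger $k$.

Suppose that $\g$ is simply-laced and $Q_{ij}=t_{ij}(u-v)$ along the edges. Then $b_{ij,r}=a_{ij}v^r$, and along an edge $J^{ij}_{1,1}=(u-v)$. So (R1)--(R4) are equivalent to the relations (C1)--(C6) of \cite{BHLW}.

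The idempotented form $\dcur$ is the category whose objects are the weights $\nu$, with $\xi_{i,0}1_\nu=\langle i,\nu\rangle1_\nu$. As in \cite{BHLW}, other characteristics are handled by divided powers. Suppose $Q$ comes from a noetherian domain $O$ of characteristic $0$ mapping to $\kk$; one can always take $O=\mathbb O$. Over the fraction field of $O$, take the $O$-linear subcategory generated by the elements $(x^\pm_{i,r})^k1_\nu/k!$. Its base change to $\kk$ is $\dcur$.

In characteristic $0$, the {\bf global Weyl module} $\mathbb W(\lambda)$ is generated by a vector $w$ of weight $\lambda$ subject to $x^+_{i,r}w=0$ and $(x^-_{i,0})^{m_i+1}w=0$. The {\bf local Weyl module} $W(\lambda)$ is its quotient by the relations $\xi_{i,r}w=0$ for $r>0$.

\subsection{One half of the current algebra}
Now let $\kk$ be any field. Put $\Gamma_i=\bigoplus_{k\ge0}\Sym_{k\alpha_i}\,x_i^{(k)}$, where the $x_i^{(k)}$ are symbols. Multiply by summing over shuffles of the variables, and comultiply by splitting the variables into two groups. This is the divided power bialgebra of the vector space $\kk[u]$. It is commutative, and has a basis of monomials in the elements $x_{i,r}^{(k)}=(u_1\cdots u_k)^rx_i^{(k)}$ with distinct $r$. For $p=\sum p_ru^r$ with coefficients in any commutative algebra, the series
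\[X_i(p)=\sum_kp(u_1)\cdots p(u_k)\,x_i^{(k)}=\prod_r\sum_kp_r^k\,x^{(k)}_{i,r}\]
is group-like, and $X_i(p)X_i(p')=X_i(p+p')$. Such series are read one weight at a time.

Let $T$ be the free product of the $\Gamma_i$. It is graded by weight in $Y^+$ and by degree, with $x_i^{(k)}$ of weight $k\alpha_i$ and degree $0$. The space $T_\alpha$ is a sum of tensor products $\bigotimes_s\Sym_{k_s\alpha_{i_s}}$, so it is a $\Sym_\alpha$-module. The product and coproduct are linear for these actions. For $i\ne j$, put
\[\theta^{ij}_{k,l}=\sum_{s=0}^k(-1)^s\,x_i^{(k-s)}x_j^{(l)}x_i^{(s)},\]
and define
\[\A=T\big/\big(J^{ij}_{k,l}\,\theta^{ij}_{k,l}\ :\ i\ne j,\ k,l\ge1\big),\qquad
M(\lambda)=\A\Big/\sum_{i,\,k\ge1}\A\,J^\lambda_{i,k}x_i^{(k)} .\]
The relations of $\A$ also hold for $k=0$, where the ideal is zero, and for $l=0<k$, where $\theta^{ij}_{k,l}=0$. Since $\sum_{k,l}\theta^{ij}_{k,l}=X_i(1)X_j(1)X_i(-1)$ is group-like, Lemma~\ref{lem:J}(4) shows that $\A$ is a cocommutative bialgebra. Its bigraded pieces are finite dimensional and lie in nonnegative degrees. Both $\A_\alpha$ and $M(\lambda)_\alpha$ are $\Sym_\alpha$-modules. A subscript $+$ will denote an augmentation ideal.

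Replacing $\Sym$ by $\hSym$ throughout gives bialgebras $\widehat\Gamma_i$, $\widehat T$ and $\hA$, and a homomorphism $\A\to\hA$. We do not assume that it is injective.

\begin{lem}\label{lem:char0}
In characteristic $0$, the algebra $\A$ is generated by the $x_{i,r}=x_{i,r}^{(1)}$, subject to $[x_{i,r},x_{i,s}]=0$ and \textup{(R4)}.
\end{lem}
\begin{proof}
The algebra $\Gamma_i$ is a polynomial ring in the $x_{i,r}$, and the relations with $l=1$ are (R4). We have $l!\,\theta^{ij}_{k,l}=\sum\theta^{ij}_{k_1,1}\cdots\theta^{ij}_{k_l,1}$, summed over $k_1+\dots+k_l=k$. By Lemma~\ref{lem:J}(4), the other relations follow.
\end{proof}

\section{A homomorphism from the current algebra}\label{sec:hom}

The nilHecke algebra $R_{k\alpha_i}$ is a matrix algebra over $\Sym_{k\alpha_i}$. Let $P_i^{(k)}$ be its indecomposable projective module. The map $gx_i^{(k)}\mapsto g[1_{P_i^{(k)}}]$ identifies $\Gamma_i$ with $\bigoplus_k\Tr(R_{k\alpha_i})$. It is multiplicative because the trace of multiplication by an $S_k\times S_l$-invariant polynomial, over the symmetric polynomials, is the sum of its shuffles. We obtain a homomorphism $\rho\colon T\to\Tr(R)$ that is linear over each $\Sym_\alpha$.

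\subsection{The relations}
Let $e(*,i^k)$ be the sum of the idempotents $e(\mathbf i)$ ending in at least $k$ letters $i$. For a module $N$, let $\overline N$ be its largest quotient killed by $e(*,i)$. The next lemma is a variant of an exact sequence of Kang and Kashiwara \cite{KK}; see also \cite{Vera}.

\begin{lem}\label{lem:exact}
If $e(*,i)N=0$, there is an exact sequence
\[0\to N\circ R_{\alpha_i}\to R_{\alpha_i}\circ N\to\overline{R_{\alpha_i}\circ N}\to0 .\]
\end{lem}
\begin{proof}
By the Mackey filtration \cite[\S2.6]{KL1}, applying $e(*,i)$ to either induced module gives $N\otimes\kk[y]$. Frobenius reciprocity gives a map $f\colon N\circ R_{\alpha_i}\to R_{\alpha_i}\circ N$ that is bijective on this subspace. Its cokernel is as stated.

The intertwiners of \cite[\S1.3]{KKK} give maps $r\colon R_{\alpha_i}\circ N\to N\circ R_{\alpha_i}$ and $r'$ in the opposite direction. The composite $r'r$ is induced by the endomorphism $\sum_{\mathbf i}\prod_{a:\,i_a\ne i}Q_{ii_a}(y,y_a)e(\mathbf i)$ of $\kk[y]\otimes N$. On each $e(\mathbf i)N$ this is a polynomial in $y$ with invertible leading coefficient. As induction is exact, $r$ is injective. The endomorphism $rf$ is induced from its restriction to $N\otimes\kk[y]$, which is injective. So $rf$ and $f$ are injective.
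\end{proof}

\begin{prop}\label{prop:rho}
The map $\rho$ factors through $\A$.
\end{prop}
\begin{proof}
Fix $i\ne j$ and $l\ge1$. Put $N_0=P_j^{(l)}$ and $N_{k+1}=\overline{R_{\alpha_i}\circ N_k}$. Work in the Grothendieck group of graded projectives with shifts forgotten, which is free abelian. By Lemma~\ref{lem:exact}, $N_k$ has a finite projective resolution whose class is $(\ad x_i)^kx_j^{(l)}=k!\,\theta^{ij}_{k,l}$. Here we write $x_i^{(k)}$ for the class of $P_i^{(k)}$, and $x_i=x_i^{(1)}$.

Now $N_k=\overline{R_{\alpha_i}^{\circ k}\circ N_0}$ is a sum of $k!$ shifted copies of $N=\overline{P_i^{(k)}\circ P_j^{(l)}}$. As KLR algebras are noetherian, $N$ has a finite resolution by finitely generated projectives. Its class is $\theta^{ij}_{k,l}$.

The element $\widetilde Q(y_k)e(i^kj^l)$ is the diagram which moves the $k$th strand to the far right and back. It therefore kills $N$. By Lemma~\ref{lem:J}(3), the central ideal $J^{ij}_{k,l}$ kills $e(i^kj^l)N$, and this subspace generates $N$. Now apply Lemma~\ref{lem:euler}.
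\end{proof}

\subsection{Surjectivity}
Surjectivity of $\rho$ is known \cite{BHLW,SVV}. We need a refinement which keeps track of the cyclotomic ideal.

\begin{prop}\label{prop:surj}
Over any commutative ring, the kernel of $\Tr(R)\to\Tr(R^\lambda)$ is the left ideal generated by the $\rho(J^\lambda_{i,k}x_i^{(k)})$ with $k\ge1$. Moreover, $\Tr(R)$ is generated by the $\rho(\Gamma_i)$.
\end{prop}
\begin{proof}
Fix $\alpha$ and $i$, and write $e_k=e(*,i^k)$. Let $\mathcal I_k\subset R_{k\alpha_i}$ be the ideal generated by $y_k^{m_i}$, placed on the last $k$ strands. Let $U_k\subset\Tr(R_\alpha)$ be the image of $\mathcal I_k\,e_kR_\alpha e_k$. The kernel in question is the sum over $i$ of the spaces $U_1$, and it contains the stated left ideal.

Put $P=R_{\alpha-k\alpha_i}\otimes R_{k\alpha_i}$. By the basis theorem, $e_kR_\alpha e_k=P+\sum_{s\ge1}P\tau_sP$. Here $\tau_s\in e_kR_\alpha e_k$ is a diagram exchanging the last $s$ strands of the first block with the first $s$ strands of the second. All these strands have color $i$, so $\tau_s=e_{k+1}\tau_se_{k+1}$. For $h\in\mathcal I_k$,
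\[[(1\otimes h)(b\otimes h_1)\tau_s(b'\otimes h_2)]=[(1\otimes h_2hh_1)\,e_{k+1}(b'b\otimes1)\tau_s]\in U_{k+1}.\]
With Lemma~\ref{lem:J}(3), this gives $U_k\subset\Tr(R)\rho(J^\lambda_{i,k}x_i^{(k)})+U_{k+1}$. Since $U_k=0$ for large $k$, the first claim follows. The second is the case $\lambda=0$, by induction on height.
\end{proof}

In particular, $\rho$ induces a surjection $M(\lambda)\to\Tr(R^\lambda)$.

\section{Correlation functions}\label{sec:corr}

\subsection{Bounded forms}
The algebra $\hA$ acts on its dual by $(a\phi)(b)=\phi(ba)$. A linear form $\phi$ on $\hA_\alpha$ has degree $d$ if it vanishes in all other degrees. Call it {\bf bounded} if $a\phi=0$ for all homogeneous $a$ of sufficiently large degree. Let $\Sh_\alpha$ be the span of the bounded homogeneous forms, and put $\Sh=\bigoplus\Sh_\alpha$. Then $\Sh_0=\kk$, and $\Sh$ is an $\hA$-module. The dual of the coproduct makes it a commutative algebra, on which the $X_i(p)$ act by algebra homomorphisms.

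For $K\subset I$, let $\Sh^{[K]}$ be the subalgebra killed by $\Gamma_{i,+}$ for all $i\in K$. Let $\Sh^\lambda$ be the subspace killed by all $J^\lambda_{i,k}x_i^{(k)}$ with $k\ge1$. Then $\Sh^0=\Sh^{[I]}$. Multiplication by an element of $\Sh^0$ commutes with the action of $\A$, so it preserves $\Sh^\lambda$.

Put $\delta_z(u)=\sum_{r\in\mathbb Z}u^rz^{-r-1}$, and consider its truncations
\[\delta^N_z(u)=\sum_{r<N}u^rz^{-r-1}=\frac{(u/z)^N}{u-z}\in\kk[u^{\pm1}]((z)).\]
When $X_i(p)$ acts on a given $\phi\in\Sh$, the terms $u^r$ of $p$ with $r$ large have no effect. So we can define
\[X_i(\e\delta_z)\phi=\sum_k\e^k\,x_i^{(k)}(z)\phi\in\Sh((z))[\e]\]
to be $X_i(\e\delta^N_z)\phi$ for any large $N$. Series of the same color commute.

\begin{lem}\label{lem:local}
Let $i\ne j$. For $g\in\hSym_{l\alpha_j}$, the operator $Y(z)=g\,\widetilde Q(z)\,x_j^{(l)}$ commutes with $X_i(\e\delta_z)$ on $\Sh$. Consequently
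\begin{equation}\label{eq:local}
Q_{ij}(z,w)^{\min(k,l)}\,[x_i^{(k)}(z),x_j^{(l)}(w)]=0\quad\text{on }\Sh .
\end{equation}
\end{lem}
\begin{proof}
Let $H_k(z)$ be the quotient of $\widetilde Q(z)$ on division by $\prod_{a\le k}(z-u_a)$. The relations of $\hA$ allow us to discard the remainder in the following computation:
\begin{align*}
X_i(-\e\delta^N_z)\,Y(z)\,X_i(\e\delta^N_z)
&=\sum_k(-\e)^k\prod_a\frac{(u_a/z)^N}{u_a-z}\;g\,\widetilde Q(z)\,\theta^{ij}_{k,l}\\
&=\sum_k\e^kz^{-kN}(u_1\cdots u_k)^N\,g\,H_k(z)\,\theta^{ij}_{k,l}.
\end{align*}
Apply this to $\phi\in\Sh$. Only finitely many $k$ contribute, for weight reasons. For $k\ge1$, the finitely many coefficients of the $k$th term have degrees tending to infinity with $N$, so they kill $\phi$ for large $N$. The term $k=0$ is $Y(z)$. This proves the first claim.

Since $Q_{ij}(z,w)\delta_w(v)=Q_{ij}(z,v)\delta_w(v)$, we have
\begin{equation}\label{eq:dress}
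\sum_l\eta^l\,Q_{ij}(z,w)^lx_j^{(l)}(w)=X_j\big(\eta\,Q_{ij}(z,v)\delta_w(v)\big).
\end{equation}
Each coefficient of $\eta^lw^s$ on the right is a sum of operators $Y(z)$, only finitely many of which act nontrivially on a given vector. This gives \eqref{eq:local} with exponent $l$. Exchanging $i$ and $j$ gives exponent $k$.
\end{proof}

\subsection{The filtration by multipartitions}
A {\bf configuration} $\mu$ of weight $\alpha$ is a finite list of points $a$, each with a color $i_a$, a size $\mu_a\ge0$ and a variable $z_a$ of degree $2d_{i_a}$, such that $\sum\mu_a\alpha_{i_a}=\alpha$. Up to reordering and omitting points of size $0$, this is an $I$-tuple of partitions. Fix a total order on these tuples refining the dominance order in each color. For $\phi\in\Sh_\alpha$, the {\bf correlation function} is
\[\phi_\mu=x_{i_1}^{(\mu_1)}(z_1)\cdots x_{i_n}^{(\mu_n)}(z_n)\phi\in\kk((z_1))\cdots((z_n)).\]
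By \eqref{eq:local}, the series
\begin{equation}\label{eq:P}
P_\mu=\phi_\mu\prod_{a<b,\ i_a\ne i_b}Q_{i_ai_b}(z_a,z_b)^{\min(\mu_a,\mu_b)}
\end{equation}
does not depend on the order of the points. So the exponent of each variable in it is bounded below. It is also a finite sum of homogeneous series, and hence is a Laurent polynomial. Thus $\phi_\mu$ is the expansion of a rational function that does not depend on the order of the points. Since the $X_i$ are group-like,
\begin{equation}\label{eq:prod}
(\phi\psi)_\mu=\sum_{\mu'+\mu''=\mu}\phi_{\mu'}\psi_{\mu''},
\end{equation}
where sizes are added pointwise. Put
\[\omega_{ab}=\begin{cases}(z_a-z_b)^2&i_a=i_b,\\Q_{i_ai_b}(z_a,z_b)^{-1}&i_a\ne i_b,\end{cases}\qquad
D_\mu=\prod_{a<b}\omega_{ab}^{\min(\mu_a,\mu_b)}.\]
For $\mu$ with all sizes positive, let $\Sym(\mu)$ be the ring of polynomials in the $z_a$ that are symmetric in the points of each given color and size. Let $\hSym(\mu)$ be its Laurent version. Let $\Sh_{\le\mu}$ consist of the $\phi\in\Sh_\alpha$ with $\phi_\nu=0$ for all $\nu>\mu$.

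\begin{prop}\label{prop:filt}\hfill
\begin{enumerate}
\item If all correlation functions of $\phi$ vanish, then $\phi=0$.
\item If $\phi\in\Sh_{\le\mu}$, its {\bf symbol} $\sigma_\mu(\phi)=\phi_\mu/D_\mu$ lies in $\hSym(\mu)$.
\end{enumerate}
\end{prop}
\begin{proof}
Note first that for $\psi\in\Sh$, the value $\psi(X_i(p))$ is a polynomial in finitely many of the coefficients $p_r$. This follows from boundedness and homogeneity. The same holds for $\psi(bX_i(p))$ with $b\in\hA$.

(1) By induction on the weight, $x_i^{(k)}(z)\phi=0$ for all $i$ and all $k\ge1$. Hence $X_i(\sum_{a=1}^n\e_a\delta_{z_a})\phi=\phi$ for every $n$. By the Vandermonde determinant, any $n$ consecutive coefficients of $\sum_{a=1}^n\e_a\delta_{z_a}$ are algebraically independent. So the polynomial $\phi(b(X_i(p)-1))$ vanishes for every $b$. Thus $\phi$ is killed by every $\widehat\Gamma_{i,+}$, and $\phi=0$ if its weight is nonzero. In weight zero there is nothing to prove.

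(2) Take two points of the same color $i$ and sizes $k\ge l$, and list them first. Let $\psi\in\Sh_{(k+l)\alpha_i}$ be any coefficient of the result of applying the remaining series to $\phi$. Put
\[F=\psi\big(X_i(\e_1\delta_{z_1}+\e_2\delta_{z_2})\big),\quad s=z_1-z_2,\quad\eta_1=\e_1+\e_2,\quad\eta_2=s\e_1 .\]
The argument of $X_i$ equals $\eta_1\delta_{z_2}+\eta_2(\delta_{z_1}-\delta_{z_2})/s$. Hence $F\in L[\eta_1,\eta_2]$, where $L=\kk[z_1^{\pm1},z_2^{\pm1}]$.

Moving size from the smaller point to the larger raises $\mu$ in the dominance order. So $F$ contains no monomial $\e_1^{k'}\e_2^{l'}$ with $\min(k',l')<l$. Therefore, in $L[s^{-1}][\eta_1,\eta_2]$, it is divisible by
\[\eta_2^l(\eta_2-s\eta_1)^l=(-1)^ls^{2l}\e_1^l\e_2^l .\]
This polynomial is monic in $\eta_2$, so the quotient lies in $L[\eta_1,\eta_2]\subset L[\e_1,\e_2]$. Thus $s^{2l}$ divides $F$ in $L[\e_1,\e_2]$, and hence divides $P_\mu$. These factors are coprime for different pairs of points, so $\phi_\mu/D_\mu$ is a Laurent polynomial. Both $\phi_\mu$ and $D_\mu$ have the required symmetry.
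\end{proof}

\subsection{Residues}
Consider an element $h\,x_{i_1}^{(k_1)}\cdots x_{i_r}^{(k_r)}\in\widehat T_\alpha$, where $h\in\bigotimes_s\hSym_{k_s\alpha_{i_s}}$. Name its variables $z_1,\dots,z_n$ from left to right. Let $\Omega=\prod_{a<b}\omega_{ab}$, with each $\omega_{ab}$ expanded in nonnegative powers of $z_b$. For $g\in\hSym_\alpha$, define
\begin{equation}\label{eq:kappa}
\kappa_g\big(h\,x_{i_1}^{(k_1)}\cdots x_{i_r}^{(k_r)}\big)=\frac1{k_1!\cdots k_r!}\Res\,(gh\,\Omega),
\end{equation}
where $\Res$ is the coefficient of $(z_1\cdots z_n)^{-1}$.

We read this formula over $\mathbb O$ and then specialize to $\kk$. To see that this is possible, note that in each block of $k$ variables the integrand is $\Delta^2F$ with $F$ symmetric, and
\[\Res(\Delta^2F)=k!\,\Res(z_1^{k-1}z_2^{k-2}\cdots z_{k-1}\,\Delta F).\]
The factorials in \eqref{eq:kappa} make the formula compatible with the shuffle product of adjacent blocks of the same color. So $\kappa_g$ is a linear form on $\widehat T_\alpha$. Let $\pi^\lambda\in\Sym_\alpha$ be the product of all the variables, those of color $i$ being raised to the power $m_i$. We write $\pi^{-\lambda}$ for its inverse.

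\begin{prop}\label{prop:kappa}\hfill
\begin{enumerate}
\item $\kappa_g\in\Sh_\alpha$. If $g$ is homogeneous, $\kappa_g$ has degree $-(\alpha,\alpha)-\deg g$.
\item $(\kappa_g)_\mu=g\,\Omega$ if all sizes in $\mu$ are $1$, and $(\kappa_g)_\mu=0$ if some size exceeds $1$.
\item If $\pi^\lambda g$ has no negative powers of the variables of color $i$, then $\kappa_g$ is killed by $J^\lambda_{i,k}x_i^{(k)}$ for all $k\ge1$.
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to work over $\mathbb O$, where we may divide by integers.

(1) We show that $\kappa_g(a\cdot h\theta^{ij}_{k,l}\cdot b)=0$ for $h\in\hSym\cdot J^{ij}_{k,l}$. Take the residues in the variables of $a$ and $b$ first. For degree reasons, only finitely many terms of the cross factors contribute. The effect is to replace $g$ by a symmetric Laurent polynomial in the middle variables. So we may assume $a=b=1$. Then, up to a nonzero rational factor, the value is
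\[\Res\Big(gh\,\Delta(u)^2\Delta(v)^2\prod_{s=1}^kE(u_s)\Big),\]
where $E(z)$ is the expansion of $1/\widetilde Q(z)$ at $z=\infty$ minus its expansion at $z=0$. Both expansions have coefficients that are Laurent polynomials in the $v_b$. Since $\widetilde Q(z)E(z)=0$, the residue vanishes by Lemma~\ref{lem:J}(2). So $\kappa_g$ factors through $\hA$.

The degree is read off from \eqref{eq:kappa}. The factors of $\Omega$ joining an initial segment of the variables to the final segment contain only nonnegative powers of the latter. So the residue vanishes when the final segment of the word has large degree, and $\kappa_g$ is bounded.

(2) The first claim is the definition. The second follows because $k!\,x_i^{(k)}(z)=x_i^{(1)}(z)^k$ and $\Omega$ vanishes when two variables of the same color coincide.

(3) Take a word ending in $hx_i^{(k)}$ with $h\in J^\lambda_{i,k}$. By Lemma~\ref{lem:J}(2), $h\Delta$ is a sum of terms each divisible by $z_a^{m_i}$, for some $z_a$ in the last block. The corresponding term of the integrand has no negative power of $z_a$.
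\end{proof}

\begin{prop}\label{prop:gen}\hfill
\begin{enumerate}
\item If $f\in\hSym(\mu)$ has no negative powers of the variables with colors in $K$, then $f$ is the symbol of an element of $\Sh^{[K]}\cap\Sh_{\le\mu}$.
\item $\Sh^\lambda$ is spanned by the products $\kappa_{\pi^{-\lambda}g}\,\psi$, with $g$ a symmetric polynomial and $\psi\in\Sh^0$.
\item $\sum_\alpha\dim_q\Sh^\lambda_\alpha\,e^\alpha=\mathsf H_\lambda$, with coefficients expanded in powers of $q^{-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $E_m=\{a:\mu_a\ge m\}$ and $\gamma_m=\sum_{a\in E_m}\alpha_{i_a}$. Take $g_m\in\hSym_{\gamma_m}$ and put $\phi=\prod_m\kappa_{g_m}$. By \eqref{eq:prod} and Proposition~\ref{prop:kappa}(2), $\phi_\nu$ is a sum over the ways of choosing, for each $m$, a set of points of weight $\gamma_m$, so that each point $a$ is chosen $\nu_a$ times. Such a choice exists only if $\mu$ dominates $\nu$ in every color. For $\nu=\mu$, the only choice is $(E_m)_m$. Hence
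\begin{equation}\label{eq:symbol}
\phi\in\Sh_{\le\mu},\qquad\sigma_\mu(\phi)=\prod_mg_m(z_a:a\in E_m).
\end{equation}
For polynomial $g_m$, these products span a subalgebra of $\Sym(\mu)$. In each color, the elementary symmetric functions of $E_m\setminus E_{m+1}$ are polynomials in those of $E_m$ and $E_{m+1}$. So this subalgebra is all of $\Sym(\mu)$. Negative powers can be absorbed into $g_1$. Now (1) follows from Proposition~\ref{prop:kappa}(3) with $\lambda=0$. In the same way, every element of $\prod_az_a^{-m_{i_a}}\Sym(\mu)$ is the symbol of a sum of products as in (2) lying in $\Sh^\lambda\cap\Sh_{\le\mu}$.

Conversely, let $\phi\in\Sh^\lambda$. Write $\delta_z=\delta^-_z+\delta_z^+$. Here $\delta_z^-=\delta_z^0$ is a power series in $z$, and $\delta^+_z=1/(z-u)$ is expanded in powers of $z^{-1}$. Then $X_i(\e\delta_z)\phi=X_i(\e\delta^-_z)X_i(\e\delta^+_z)\phi$. By Lemma~\ref{lem:J}(1), $z^{m_i}X_i(\e\delta^+_z)\phi$ has no negative powers of $z$. So the same holds for $z^{m_i}x_i^{(k)}(z)\phi$. Listing each point last in turn, we see that $\prod_az_a^{m_{i_a}}P_\mu$ is a polynomial. Therefore
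\[\sigma_\mu(\Sh^\lambda\cap\Sh_{\le\mu})=\prod_az_a^{-m_{i_a}}\,\Sym(\mu).\]
With Proposition~\ref{prop:filt}(1), induction on $\mu$ gives (2).

By \eqref{eq:symbol} and Proposition~\ref{prop:kappa}(1), a homogeneous form with symbol $f\prod_az_a^{-m_{i_a}}\neq0$ has degree $2(\lambda,\gamma_1)-\sum_m(\gamma_m,\gamma_m)-\deg f$. Summing over a basis of $\Sym(\mu)$, and then over $\mu$, gives \eqref{eq:H}.
\end{proof}

\section{Injectivity results}\label{sec-placeholder}\label{sec:inj}

\subsection{An extension theorem}
We solve an extension problem one color at a time. The following lemma lets us combine the solutions.

\begin{lem}\label{lem:patch}
Let $K\subset I$ and $j\notin K$. If $\psi\in\Sh$ is killed by $\A\Gamma_{i,+}\cap\A\Gamma_{j,+}$ for every $i\in K$, then $\psi\in\Sh^{[K]}+\Sh^{[j]}$.
\end{lem}
\begin{proof}
Call a series {\em admissible} in $(z,w)$ if none of its monomials has negative exponents of both $z$ and $w$. We first show that for $i\in K$,
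\begin{equation}\label{eq:adm}
Q_{ij}(z,w)^{\min(k,l)}\,x_i^{(k)}(z)\,x_j^{(l)}(w)\,\psi\quad\text{is admissible.}
\end{equation}
The hypothesis is symmetric in $i$ and $j$. So by \eqref{eq:local} it suffices to prove this with exponent $l$.

For $k,l\ge1$ and $g\in J^{ij}_{k,l}$, the relation $g\theta^{ij}_{k,l}=0$ shows that $g\,x_i^{(k)}x_j^{(l)}$ lies in $\A\Gamma_{i,+}\cap\A\Gamma_{j,+}$. Hence it kills $\psi$. Put $X^\pm=X_i(\e\delta_z^\pm)$ and $Y^\pm=X_j(\eta\,Q_{ij}(z,v)\delta_w^\pm(v))$. By \eqref{eq:dress} and Lemma~\ref{lem:local}, the generating function of the series in question is
\[X_i(\e\delta_z)\,Y^-Y^+\psi=Y^-X_i(\e\delta_z)\,Y^+\psi=Y^-X^-\,(X^+Y^+\psi).\]
The coefficient of $\e^k\eta^l$ in $X^+Y^+\psi$ is the Laurent polynomial
\[\frac{\widetilde Q(z)}{\prod_a(z-u_a)\prod_b(w-v_b)}\;x_i^{(k)}x_j^{(l)}\psi .\]
If $l=0$, it does not involve $w$. If $l\geq1$, it has no negative powers of $z$, by Lemma~\ref{lem:J}(1). So $X^+Y^+\psi$ is admissible. As $Y^-X^-$ is a power series in $z$ and $w$, we obtain \eqref{eq:adm}.

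We may assume that $\psi$ has a single weight and lies in $\Sh_{\le\mu}$. Take a point with variable $z$ and color in $K$, and a point with variable $w$ and color $j$, and list them last. By \eqref{eq:adm}, the Laurent polynomial $P_\mu$ of \eqref{eq:P} is admissible in $(z,w)$. It equals $\sigma_\mu(\psi)$ times a product of differences of variables of the same color. The quotient of all Laurent polynomials by the admissible ones is
\[z^{-1}w^{-1}\kk[z^{-1},w^{-1}]\otimes\kk[z_c^{\pm1}:\text{other points }c].\]
Each of $z_c-z$, $z_c-w$ and $z_c-z_{c'}$ acts injectively on it, since $z$ and $w$ act locally nilpotently. The difference $z-w$ does not occur, as the colors differ. So $\sigma_\mu(\psi)$ is admissible for every such pair of points.

Write $\sigma_\mu(\psi)=f'+f''$, where $f'$ collects the monomials with no negative exponent of color $j$. Both summands lie in $\hSym(\mu)$, and $f''$ has no negative exponent with color in $K$. By Proposition~\ref{prop:gen}(1), they are the symbols of elements $\psi'\in\Sh^{[j]}$ and $\psi''\in\Sh^{[K]}$ of $\Sh_{\le\mu}$. The difference $\psi-\psi'-\psi''$ satisfies the hypothesis and lies in a lower step of the filtration. We conclude by induction on $\mu$.
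\end{proof}

\begin{thm}\label{thm:ext}
Let $V'\subset V$ be finite dimensional $\A$-modules, graded by weight and degree. Every homogeneous module map $f\colon V'\to\Sh$ extends to a homogeneous module map $V\to\Sh$.
\end{thm}
\begin{proof}
By induction we may assume $V=V'\oplus\kk v$ with $v$ homogeneous. Then $c(a)=f(av)$ is an $\A$-linear map $\A_+\to\Sh$, which vanishes on all but finitely many bigraded pieces. Call any such map a {\em cocycle}. For $\phi\in\Sh$, the map $a\mapsto a\phi$ is a cocycle, by boundedness. It suffices to show that every cocycle $c$ has this form, since we can then send $v$ to the appropriate homogeneous component of $\phi$.

First fix a color $j$. For $p=\sum_{r\ge0}p_ru^r$, put $C(p)=c(X_j(p)-1)$. This is a polynomial in finitely many $p_r$ with coefficients in $\Sh$. It satisfies
\[C(p+p')=X_j(p)\,C(p')+C(p).\]
Let $\zeta_r\in\Sh_{\alpha_j}$ be the form dual to $x_{j,r}$, so that $X_j(p)\zeta_r=\zeta_r+p_r$. Since $\Sh$ is a commutative algebra, we can substitute $-\zeta_r$ for $p_r$ and set $\phi_j=-C(-\zeta)$. As $X_j(p)$ is an algebra homomorphism, the identity above with $p'=-\zeta-p$ gives
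\[X_j(p)\phi_j=-\big(C(-\zeta)-C(p)\big)=\phi_j+C(p).\]
Hence $c(a)=a\phi_j$ for all $a\in\A\Gamma_{j,+}$.

Now suppose that $c$ vanishes on $\Gamma_{i,+}$ for all $i$ in a set $K$ not containing $j$. Then $\phi_j$ is killed by $\A\Gamma_{i,+}\cap\A\Gamma_{j,+}$ for $i\in K$. By Lemma~\ref{lem:patch}, $\phi_j=\phi'+\phi''$ with $\phi'\in\Sh^{[K]}$ and $\phi''\in\Sh^{[j]}$. The cocycle $a\mapsto c(a)-a\phi'$ vanishes on $\Gamma_{i,+}$ for all $i\in K\cup\{j\}$. Starting from $K=\emptyset$ and repeating, we reach a cocycle vanishing on every $\Gamma_{i,+}$. It is zero.
\end{proof}

\subsection{Injectivity of $\rho$}

\begin{prop}\label{prop:M}
The space $M(\lambda)_\alpha$ is finite dimensional, and every linear form on it is the restriction of $\kappa_{\pi^{-\lambda}g}$ for some $g\in\Sym_\alpha$. Moreover $\sum_\alpha\dim_qM(\lambda)_\alpha\,e^\alpha=\mathsf H_\lambda/\mathsf H_0$.
\end{prop}
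\begin{proof}
Let $\tau$ be a form of degree $d$ on $M(\lambda)_\alpha$. Let $V$ be the quotient of $M(\lambda)$ by all pieces of weight not $\le\alpha$ or of degree greater than $d$. It is finite dimensional, and its piece $V'$ of weight $\alpha$ and degree $d$ is a submodule. By Theorem~\ref{thm:ext}, the map $\tau\colon V'\to\kk=\Sh_0$ extends to $V\to\Sh$. The image $\phi$ of the generator lies in $\Sh^\lambda_\alpha$, and $\phi(a)=(a\phi)(1)=\tau(a)$ for $a\in\A_\alpha$.

By Proposition~\ref{prop:gen}(2), $\phi$ is a sum of products $\kappa_{\pi^{-\lambda}g}\psi$ with $\psi\in\Sh^0$. Restriction of forms to $\A$ is multiplicative, and it kills the elements of $\Sh^0$ of nonzero weight. So $\tau$ is the restriction of a single $\kappa_{\pi^{-\lambda}g}$, and we may take $g$ homogeneous. If $\tau\ne0$, then $d=d_{\lambda,\alpha}-\deg g\le d_{\lambda,\alpha}$. Thus $M(\lambda)_\alpha$ is finite dimensional.

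By Theorem~\ref{thm:ext}, the graded functor $\operatorname{Hom}_\A(-,\Sh)$ is exact on finite dimensional graded modules. Their composition factors are shifts of the trivial module, which is sent to $\Sh^0$. Apply the functor to the quotient of $M(\lambda)$ by the weights not $\le\alpha$. In weight $\alpha$ the result is $\Sh^\lambda_\alpha$, so
\[\dim_q\Sh^\lambda_\alpha=\sum_{\beta+\gamma=\alpha}\dim_qM(\lambda)_\beta\cdot\dim_q\Sh^0_\gamma .\]
Now use Proposition~\ref{prop:gen}(3).
\end{proof}

\begin{thm}\label{thm:iso}
Over any field, $\rho\colon\A\to\Tr(R)$ and $M(\lambda)\to\Tr(R^\lambda)$ are isomorphisms. The map $\Sym_\alpha\to Z(R^\lambda_\alpha)$ is surjective.
\end{thm}
\begin{proof}
Suppose first that $R^\lambda_\alpha\ne0$, and let $t$ be the symmetrizing form of Theorem~\ref{thm:known}(2). By Proposition~\ref{prop:surj}, it pulls back to a nonzero form on $M(\lambda)_\alpha$ supported in degree $d_{\lambda,\alpha}$. By Proposition~\ref{prop:M}, this is a nonzero scalar multiple of $\kappa_{\pi^{-\lambda}}$, and every form on $M(\lambda)_\alpha$ is $a\mapsto t(g\rho(a))$ for some $g\in\Sym_\alpha$. So $M(\lambda)_\alpha\to\Tr(R^\lambda_\alpha)$ is injective. If $z$ is central, then $t(z\,\cdot)$ is a trace. It therefore equals some $t(g\,\cdot)$, and $z=g$ by nondegeneracy. This proves the statement about the center.

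Now fix $\alpha$ and a degree $d$, and take all $m_i$ large. Then $R^\lambda_\alpha\ne0$ by Theorem~\ref{thm:known}(3). The ideal $J^\lambda_{i,k}$ lies in degrees at least $2d_i(m_i-k+1)$, so $\A_\alpha$ and $M(\lambda)_\alpha$ agree in degree $d$. Hence $\rho$ is injective. By Proposition~\ref{prop:surj}, it is bijective and $M(\lambda)\cong\Tr(R^\lambda)$ for every $\lambda$ and in every weight.
\end{proof}

Together with Proposition~\ref{prop:M}, this proves the dimension formula of Theorem~\ref{thm:A}. Let all $m_i$ tend to infinity, and expand coefficients in powers of $q$. Then $\mathsf H_\lambda$ tends to $1$, so
\begin{equation}\label{eq:TrR}
\sum_\alpha\dim_q\Tr(R_\alpha)\,e^\alpha=1/\mathsf H_0
\end{equation}
for every field and every homogeneous $Q$.

\section{Centers of cyclotomic quotients}\label{sec:center}

We use the fact that, over a noetherian domain, a finitely generated module with fibers of constant dimension is projective.

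\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $B$ be the polynomial ring over $\mathbb O$ in the lower coefficients of the $Q_{ij}$ and the $c_i$. Grade it so that these polynomials are homogeneous. Then $B_0=\mathbb O$, and every algebra in the theorem is a base change of the universal one $C=R^{\mathbf c}_\alpha$ over $B$. By Theorem~\ref{thm:known}(1), $C$ is finitely generated and projective.

Choose a graded map $f$ from a finitely generated free $B$-module $P$ onto the image of $\Sym_\alpha$ in $C$. Consider the complex
\[P\xrightarrow{\ f\ }C\xrightarrow{\ \ad\ }\End_B(C).\]
After any base change, the image of $f$ is the algebra of symmetric polynomials in the dots, and the kernel of $\ad$ is the center. The primes at whose residue field the complex is not exact are those where $\operatorname{rk}f+\operatorname{rk}\ad<\operatorname{rk}C$. They form a closed set defined by a homogeneous ideal. By Theorem~\ref{thm:iso}, this set contains no prime containing $B_{>0}$. Every proper homogeneous ideal is contained in such a prime, so the set is empty.

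The ranks of $f$ and $\ad$ are lower semicontinuous and have constant sum, so both are constant. Hence both cokernels are projective. It follows that $\operatorname{im}f=\ker\ad$ is a direct summand of $C$, and that this equality survives every base change. This proves the statements about the center.

The trace always commutes with base change. Any map from $B$ to a field $F$ factors through $F\otimes_{\mathbb O}B$, so $F\otimes_BC$ is symmetric by Theorem~\ref{thm:known}(2). Its trace is dual to its center. Thus $\Tr(C)$ has fibers of constant dimension, equal to the rank of the center, and is projective.
\end{proof}

\begin{cor}\label{cor:center}
Let $\kk$ be any field.
\begin{enumerate}
\item For every symmetrizable $\g$ and homogeneous $Q$, the algebra $R^\lambda_\alpha$ is zero or indecomposable.
\item For a finite graph without edge loops, with the scalars used in \cite{HMSW}, the cohomology ring $H^*(\mathfrak M_{\lambda,\alpha};\kk)$ of the Nakajima quiver variety is isomorphic to $Z(R^\lambda_\alpha)$.
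\end{enumerate}
\end{cor}
\begin{proof}
The center is a finite dimensional graded quotient of $\Sym_\alpha$, so it is zero or local. By \cite[Thm.~A(1)]{HMSW}, the cohomology ring is isomorphic to the image of $\Sym_\alpha$ in $R^\lambda_\alpha$.
\end{proof}

\section{Trace decategorification results}\label{sec:decat}

\subsection{Triangular decomposition}
Let $\U^*=\U^*_Q(\g)$ be the cyclic 2-category of \cite{cyc}, with 2-morphisms of all degrees allowed. It is defined by generators and relations over any commutative ring. Both its upward strands $\mathcal E_i$ and its downward strands $\mathcal F_i$ carry an action of the KLR algebra for $Q$. Put $Z(\nu)=\End(\mathbf 1_\nu)$.

We use the following nondegeneracy theorem. The ring $Z(\nu)$ is a tensor product of rings of symmetric functions, one for each color, generated by the bubbles. The space of 2-morphisms between two words is free over $Z(\nu)$, acting in the rightmost region. To get a basis, choose a diagram with the minimal number of crossings for each matching of the endpoints, and put any number of dots at a chosen place on each strand. The spanning argument of \cite[\S3.2]{KL3} works over any ring. Independence holds over fields of characteristic $0$ by \cite[Thm.~A]{Webu}. So the theorem holds over any domain of characteristic $0$. We use it in the form of a triangular basis, as in \cite{Bru2}.

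\begin{prop}\label{prop:tri}
Over a domain of characteristic $0$, placing downward strands, upward strands and bubbles side by side gives an isomorphism
\[\Tr(R)\otimes\Tr(R)\otimes Z(\nu)\longrightarrow\bigoplus_{\nu'}\Tr(\U^*)(\nu,\nu').\]
\end{prop}
\begin{proof}
Fix $\nu'$. By the commutation relations between the $\mathcal E_i$ and $\mathcal F_j$, every 1-morphism $\nu\to\nu'$ is a summand of a sum of words $\mathcal F_{\mathbf i}\mathcal E_{\mathbf j}\mathbf 1_\nu$. Let $C_n$ be the endomorphism algebra of the sum of these words of length at most $n$. Then $\Tr(\U^*)(\nu,\nu')=\varinjlim\Tr(C_n)$. Let $H_n\subset C_n$ be the direct sum of the algebras $R_\beta\otimes R_\gamma\otimes Z(\nu)$ acting on the words of length $n$. Let $e\in C_n$ project onto the shorter words, so that $eC_ne=C_{n-1}$.

We can choose the basis of $C_n$ to consist of products $xhy$ of the following kind. The diagram $y$ consists of dotted caps and undotted through strands, and the through strands do not cross one another. The diagram $x$ is of the same kind, with cups. The element $h$ runs over a basis of $H_m$, where $m\le n$ is the number of through strands. If $m=n$, then $x$ and $y$ are identities.

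We claim that $C_ne\otimes_{eC_ne}eC_n$ is spanned by the $xh\otimes y$ with $m<n$. Consider $f\otimes g$, composed along a word of length $m<n$, and use induction on $m$. Expand $f$ and $g$ in the basis. If a term of $f$ has a cap, or a term of $g$ has a cup, we can move it across the tensor sign and shorten the middle word. The other terms have the form $xh\otimes h'y=xhh'\otimes y$. This proves the claim.

The elements $xh\otimes y$ multiply to distinct basis vectors. So the multiplication map to $C_neC_n$ is bijective, and $C_n=H_n\oplus C_neC_n$. By Lemma~\ref{lem:split}, $\Tr(C_n)=\Tr(H_n)\oplus\Tr(C_{n-1})$. Now sum over $n$.
\end{proof}

\subsection{The trace of $\U^*_Q(\g)$}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
First let $\kk$ have characteristic $0$. Send $x^+_{i,r}$ and $x^-_{i,r}$ to the classes of an upward and a downward strand with $r$ dots. Let $\mathcal B_{i,\nu}(z)$ be the generating series of the counterclockwise bubbles of color $i$, in which the bubble with $r$ dots is the coefficient of $z^{-r-1}$. Send $\sum_r\xi_{i,r}1_\nu z^{-r-1}$ to the logarithmic derivative of $\mathcal B_{i,\nu}(z)$. These are the assignments of \cite[\S5]{BHLW}.

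The relations in one color are proved in \cite{BHLZ}, which identifies $\Tr(\U^*(\mathfrak{sl}_2))$ over $\mathbb Z$ with the divided power form of the current algebra. For $i\ne j$, relation (R3) holds because the mixed crossings are mutually inverse and commute with dots. The bubble slides of \cite{cyc} say that $\mathcal B_{i,\nu+\alpha_j}(z)$, placed to the left of an upward strand of color $j$ with dot $v$, equals $Q_{ij}(z,v)^{-1}\mathcal B_{i,\nu}(z)$ placed to its right. Taking logarithmic derivatives gives (R2) for $x^+_j$, and rotating gives it for $x^-_j$. Relation (R4) is Proposition~\ref{prop:rho}. So we have a functor $\dcur\to\Tr(\U^*)$.

By Lemma~\ref{lem:char0} and (R1)--(R3), there is a surjection
\[\A\otimes\A\otimes\kk[\xi_{i,r}:r>0]\longrightarrow\dcur\,1_\nu .\]
The $\xi_{i,r}$ with $r>0$ map to the power sums, which freely generate $Z(\nu)$. So the composite with our functor is bijective, by Theorem~\ref{thm:iso} and Proposition~\ref{prop:tri}. Hence the functor is an isomorphism.

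Now let $O$ be a noetherian domain of characteristic $0$ over which $Q$ is defined. By \eqref{eq:TrR}, each graded piece of $\Tr(R_\alpha)$ over $O$ has fibers of constant dimension, and so is projective. By Proposition~\ref{prop:tri}, $\Tr(\U^*)$ over $O$ is torsion-free, and embeds in the trace over the fraction field. It is generated by the divided powers of the $x^\pm_{i,r}$. For the two factors $\Tr(R)$ this is Proposition~\ref{prop:surj}, and for the bubbles it is the result of \cite{BHLZ} just quoted. So it is the divided power form of $\dcur$. Base change to $\kk$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:kac}
Let $\g$ be symmetric, with all $d_i=1$, and let $\kk$ have characteristic $0$. Let $A_\alpha(t)$ be the Kac polynomial of a quiver with the Cartan matrix of $\g$. In the Lie algebra defined by \textup{(R1)--(R4)}, the root space of $\alpha\in Y^+\setminus\{0\}$ has graded dimension $A_\alpha(q^2)/(1-q^2)$.
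\end{cor}
\begin{proof}
Hua's formula \cite{Hua} says that $\mathsf H_0$ is the plethystic exponential of $\sum_\alpha A_\alpha(q^2)e^\alpha/(q^2-1)$. By the proof above, $\A$ is the enveloping algebra of the sum of the positive root spaces. Now apply \eqref{eq:TrR} and the PBW theorem.
\end{proof}

\subsection{Weyl modules}

\begin{proof}[End of the proof of Theorem~\ref{thm:A}]
Let $\kk$ have characteristic $0$. The projective modules over $R^\lambda$ and over $\check R^\lambda$ form 2-representations of $\U^*$. The $\mathcal F_i$ act by induction, and the bubbles in weight $\lambda$ generate $\kk$ and $\mathbb A_\lambda$ respectively; see \cite{KK,Web} and \cite[\S7.1]{BHLW}. The class of the empty diagram satisfies the defining relations of the Weyl module. By Proposition~\ref{prop:surj}, we get surjections
\[W(\lambda)\to\Tr(R^\lambda),\qquad\mathbb W(\lambda)\to\Tr(\check R^\lambda).\]
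For $\g=\mathfrak{sl}_2$, both are isomorphisms by \cite[Thm.~A]{BHLW}.

For each $i$, the submodule of $W(\lambda)$ generated by $w$ under the generators of color $i$ is a quotient of a local Weyl module for $\mathfrak{sl}_2$. So $J^\lambda_{i,k}x_i^{(k)}$ kills $w$ for $k\geq1$, where $\A$ acts through the $x^-_{i,r}$. Since $W(\lambda)=\A w$, it is a quotient of $M(\lambda)$. The first surjection is therefore an isomorphism, by Theorem~\ref{thm:iso}.

The relations show that $\ad x^\pm_{i,0}$ is locally nilpotent on $\cur$. So $\mathbb W(\lambda)$ is integrable, and each vector of weight $\lambda$ satisfies the defining relations of $w$. Hence the $\xi_{i,r}$ act on the right by $aw\cdot\xi=a\xi w$. By the $\mathfrak{sl}_2$ case, this action factors through $\mathbb A_\lambda$. The second surjection is $\mathbb A_\lambda$-linear, and reduces to the first modulo the maximal graded ideal. Its target is projective over $\mathbb A_\lambda$ by Theorem~\ref{thm:C}. By the graded Nakayama lemma, its kernel is zero.
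\end{proof}

\end{document}
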